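\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\m}{\mathfrak m}
\newcommand{\PP}{\mathbb P}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Stable polarizations of general del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the $K$-stable and the $K$-semistable polarizations of a very
general del Pezzo surface: it is enough to test monomial valuations along pairs of
$(-1)$-curves. The same criterion holds on the blow-up $S$ of the plane in any number
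of very general points, for every polarization $L$ with $K_S\cdot L<0$.
\end{abstract}

\sloppy
\maketitle

\section{Introduction}

A polarized manifold with a constant scalar curvature K\"ahler (cscK) metric is
$K$-polystable \cite{BDL}, and a uniform version of this condition is also sufficient
\cite{Tr}. Deciding whether a given manifold is $K$-stable is a separate problem.
For the anticanonical polarization of a Fano variety, Fujita \cite{Fu} and Li \cite{Li}
reduced it to an inequality for one valuation at a time. For other polarizations,
the invariant of Dervan and Legendre \cite{DL} accounts only for test configurations with
integral central fibre, while that of Boucksom and Jonsson \cite{BJ} involves
arbitrary finite collections of valuations.

The problem is already difficult for a non-toric del Pezzo surface $S$. Such a surface is
K\"ahler--Einstein \cite{Ti}, and gluing gives stable polarizations near parts of the
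boundary of its ample cone \cite{AP}. For $K_S^2\le2$, Cheltsov and Martinez-Garcia
\cite{CM1} found an explicit stable region around $-K_S$. Unstable regions were found in
\cite{RT,CM2}. If $2(K_S\cdot L)^2<3K_S^2L^2$, then $K$-polystability implies the existence of a
cscK metric \cite{LW,ZZ}, and it can be tested on degenerations to orbifolds \cite{ZZ}.
In \cite{CM2}, a description of the whole ample cone in terms of $K$-stability is named as
the motivation for \cite{CM1,CM2}, and is considered to be probably out of reach.

We give such a description for very general surfaces. Let $L$ be an ample
$\mathbb Q$-divisor on a smooth complex surface $S$, and put $V=L^2$ and
$\nu=-K_S\cdot L/V$. For a valuation $v$ with log discrepancy $A(v)$ and
pseudo-effective threshold $\tau(v)$, and for $0<c\le\tau(v)$, let
$$
\Phi(v,c)=\int_0^c\Big(\nu\vol(L-tv)+\frac12\frac{d}{ds}\Big|_{s=0}
\vol\big(L+sK_S-(t-sA(v))v\big)\Big)dt.
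$$
Up to normalization, this is the slope invariant of \cite{RT} for small $c$, and the invariant of
\cite{DL} for $c=\tau(v)$.

Only finitely many $(-1)$-curves $C$ satisfy $L\cdot C\le-K_S\cdot L$. Let
$\mathcal V$ consist of the valuations $\ord_C$ for these curves, and of the monomial
valuations with coprime positive integer weights along two of them, $C_1$ and $C_2$, such that
$C_1\cdot C_2=1$. We prove

\begin{theorem}\label{theorem:main}
Let $S$ be the blow-up of $\PP^2$ in $n\ge2$ very general points, and let $L$ be an ample
$\mathbb Q$-divisor on $S$ such that $K_S\cdot L<0$. Then $(S,L)$ is $K$-stable
(respectively, $K$-semistable) if and only if $\Phi(v,c)>0$ (respectively,
$\Phi(v,c)\ge0$) for all $v\in\mathcal V$ and $0<c\le\tau(v)$.
\end{theorem}

For $n\le8$ the condition $K_S\cdot L<0$ is automatic, so the theorem covers the entire
ample cone. In particular, it does so in degrees one and two.

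\begin{example}
Let $C$ be a $(-1)$-curve. Suppose that the negative part of $L-cC$ is supported on
$(-1)$-curves $C_j$ with $C\cdot C_j=1$. Then
$$
\Phi(\ord_C,c)=cL\cdot C+c^2-\frac\nu3\Big(c^3+3c^2L\cdot C-\sum_j(c-L\cdot C_j)^3\Big).
$$
This is half of the Donaldson--Futaki invariant of the flopped slope test configuration
of \cite{CR,CM2}. Thus Theorem~\ref{theorem:main} says that these obstructions become complete
once we add their weighted versions at the points where two $(-1)$-curves meet.
\end{example}

The theorem has two limitations. We do not prove uniform $K$-stability, so we do not obtain
cscK metrics outside the range of \cite{LW,ZZ}. We also do not treat special surfaces, although
generality is used only through Lemma~\ref{lemma:general}.

To prove the theorem, we minimize the normalized Mabuchi functional among filtrations given
by a bounded number of valuations. Each valuation of a minimizer has Okounkov polygons
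(cf.\ \cite{KLM}), which carry a signed boundary measure, and the first variation is the
functional used by Donaldson for toric surfaces \cite{Do}. We show that most polygons violate
the resulting inequality. What remains is a single valuation along $(-1)$-curves.

Section~\ref{section:preliminaries} contains auxiliary results. The polygons are constructed in
Section~\ref{section:polygons}. In Section~\ref{section:roots} we study the valuations
at which a minimizer can start, and in Section~\ref{section:proof} we prove
Theorem~\ref{theorem:main}. Three elementary inequalities for convex polygons are proved in
Appendix~\ref{section:inequalities}.

\section{Preliminaries}\label{section:preliminaries}

Let $S$ and $L$ be as in Theorem~\ref{theorem:main}. By a \emph{filtration} $\varphi$ we mean
a number $T$, quasi-monomial valuations $v_1,\dots,v_N$ and numbers $c_i<T$ with the following
property: for every $t<T$, the sections of $mL$ with $v_i\ge m(t-c_i)$ for all $i$ form a
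graded linear series of positive volume.

Suppose that $v_i=\lambda_i\ord_{E_i}$ for curves $E_i$ on a smooth model
$\pi\colon Y\to S$. Then this volume is $P_t^2$, where $P_t$ is the positive part of
$\pi^*L-\sum\lambda_i^{-1}(t-c_i)_+E_i$. If a curve is repeated, we keep its largest
coefficient. Put $N_t=\pi^*L-P_t$ and $h_i(t)=\frac12\partial P_t^2/\partial c_i$.
We call $v_i$ and $E_i$ \emph{active} at time $t$ if $h_i(t)>0$, in which case
$h_i(t)=\lambda_i^{-1}P_t\cdot E_i$. Let $D_t$ be the sum of the active curves. Then
\begin{equation}\label{equation:derivative}
\begin{split}
(K_Y+D_t)\cdot P_t&=\pi^*K_S\cdot P_t+\sum A(v_i)h_i(t)\\
&=\frac12\frac d{ds}\Big|_{s=0}\vol\Big(L+sK_S-\sum\big(t-c_i-sA(v_i)\big)_+v_i\Big).
\end{split}
\end{equation}

\begin{remark}
An irrational valuation is monomial, with real weights $a$ and $b$, at a node on some model.
We then let $E_i$ be the formal exceptional curve of the weighted blow-up. It has square
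$-1/ab$, and meets the two branches with multiplicities $1/a$ and $1/b$. The computations on $Y$
below involve finitely many curves and are continuous in the weights, so we write them
for divisorial valuations. In the irrational case $E_i$ has only these two special points,
and integrality refers to the lattice of exponents at the node.
\end{remark}

For $\sigma\in\mathbb R$, let
$$
F_\sigma(t)=(K_Y+D_t)\cdot P_t+\sigma P_t^2+(\nu-\sigma)V,\qquad
M_\sigma(\varphi)=\int_{-\infty}^TF_\sigma(t)\,dt.
$$
Then $M_\sigma=M_0-\sigma J$, where $J=\int_{-\infty}^T(V-P_t^2)dt>0$. Put
$\sigma(\varphi)=M_0/J$. Up to a factor, this is the quotient that defines Sha's threshold
\cite{Sha}. The numbers $M_\nu(\varphi)$ and $\sigma(\varphi)-\nu$ have the same sign.
For a single valuation with $c_1=0$ we have $M_\nu=\Phi(v_1,T)$.

\begin{lemma}\label{lemma:Mabuchi}
Every non-trivial normal test configuration of $(S,L)$ defines a filtration $\varphi$ with
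divisorial $v_i$, and its non-Archimedean Mabuchi functional equals $2M_\nu(\varphi)/V$.
\end{lemma}

\begin{proof}
We use \cite[\S5, \S7]{BHJ}. On a smooth model dominating $S\times\PP^1$, write the central
fibre as $\sum b_i\mathcal E_i$ and the polarization as
$\mathcal L=L+\sum b_ic_i\mathcal E_i$. We may assume that $c_i>0$ and that $\mathcal L$ is nef
and big. The $\mathcal E_i$ give valuations $v_i$, one of which is trivial and only bounds $T$.
The weight decomposition gives $\vol(\mathcal L)=3\int_0^TP_t^2dt$, and the same holds for
nearby classes. Differentiating \cite{BFJ} in the direction
$\mathcal K=K_S+\sum b_iA(v_i)\mathcal E_i$, we get
$\mathcal K\cdot\mathcal L^2=2\int_0^T(K_Y+D_t)\cdot P_t\,dt$. The Mabuchi functional is
$(\mathcal K\cdot\mathcal L^2+\frac23\nu\mathcal L^3)/V$.
\end{proof}

The Donaldson--Futaki invariant is at least the Mabuchi functional, with equality after
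a base change \cite{BHJ}. So either can be used to test $K$-stability.

Define the \emph{complexity} of a valuation centred at a point to be the number of free points
that immediately follow a satellite point in its sequence of centres (see \cite{FJ}).
Monomial valuations have complexity $0$, and we assign complexity $0$ to valuations centred at
curves. A valuation of finite complexity and finite log discrepancy is quasi-monomial.
Let $\mathcal F(N,g)$ be the set of filtrations with at most $N$ valuations, all of complexity at
most $g$. The next proof adapts the generic limit argument of Blum and Jonsson \cite{BlJ}.

\begin{lemma}\label{lemma:minimum}
The function $\sigma$ attains its infimum on $\mathcal F(N,g)$.
\end{lemma}

\begin{proof}
Take a minimizing sequence $\varphi_k$ with $T=0$ and $J=1$. All limits are taken along an
ultrafilter. For some constant $C$ we have
$|\pi^*K_S\cdot N_t|\le C\pi^*L\cdot N_t\le C(V-P_t^2)$. Hence $\sum A(v_i)\int h_i$ is bounded.
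Recall that $v\le A(v)\ord_p$ for every point $p$ in the centre of $v$.

Suppose that $A(v_i)\to\infty$. Then $c_i/A(v_i)\to0$, since otherwise $V-P_t^2$ would be
bounded below on the long interval $[c_i/2,0]$. The energy $-J$ is concave in the $c_i$.
So deleting all such valuations changes $J$ by at most $2\sum|c_i|\int h_i$, which tends to $0$.

For the remaining valuations, $A(v_i)$ and $c_i$ are bounded. Their limits are valuations over
the ultrapower of $\mathbb C$. This field is isomorphic to $\mathbb C$ over a countable field of
definition of $S$, so we regard the limits as valuations on $S$. Any finite part of the sequence
of centres of a limit is a limit of sequences of centres. Hence neither the complexity nor
the log discrepancy increases in the limit.

We claim that the volumes converge. A linear system that satisfies the vanishing conditions
strictly in the limit lifts to almost all $k$, which gives one inequality. For the other,
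choose a very ample $H$ such that $H'=K_S+3H$ is effective. Let $\mathcal J$ be the $m$th
asymptotic multiplier ideal of the graded series at stage $k$. Then
$\mathcal O(mL+H')\otimes\mathcal J$ is globally generated \cite[\S11.2]{La}, and
$v_i(\mathcal J)\ge m(t-c_i)-A(v_i)$. We get a subspace of $H^0(mL+H')$ with these orders of
vanishing, whose moving part has square at least $m^2P_t^2$. Pass to the limit in $k$,
and then let $m\to\infty$. This proves the claim, also for $L+sK_S$ with $s$ small.
Trivial limit valuations impose no condition for $t<0$, and we drop them.

The square root of the volume in \eqref{equation:derivative} is concave in $s$, and its limit is
differentiable. So the derivatives converge, where we use the log discrepancies of the limit
valuations. This remains true if we restore the deleted valuations, because they only
decrease the volumes and do not change the limit at $s=0$. By Fatou's lemma, the limit
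filtration has $J=1$ and $M_0\le\lim M_0(\varphi_k)$.
\end{proof}

The following is a logarithmic version of a dimension count for rational curves
(cf.\ \cite{dF}).

\begin{lemma}\label{lemma:general}
Let $B\subset Y$ be a simple normal crossing divisor that contains all $\pi$-exceptional curves.
Suppose that $K_Y+B$ is not pseudo-effective. Then $B$ is a disjoint union of trees of rational
curves. Let $\Theta\subset\pi(B)$ be a $(-1)$-curve, or a sum of two $(-1)$-curves with
intersection number $1$, or zero. Then every curve $C\subset\pi(B)$ satisfies
$$
(K_S+\Theta)\cdot C\le0\qquad\text{and}\qquad K_S\cdot C+\mult_pC\le0\quad\text{for all }p.
$$
\end{lemma}

\begin{proof}
The first assertion follows from $h^1(\mathcal O_B)=h^0(K_Y+B)=0$. We may assume that
$C\not\subset\Theta$, and that $B$ is the total transform of $\Theta+C$ on its minimal log
resolution. By \cite[Theorem~1.1]{KM}, a smooth surface of negative logarithmic Kodaira dimension
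is dominated by images of $\mathbb A^1$. On the closure of a general such curve,
$T_Y(-\log B)$ is nef and $K_Y$ is negative. So $\Omega_Y(\log B)\otimes K_Y$ has no sections,
that is, $H^2(T_Y(-\log B))=0$.

The pairs $(Y,B)$ form countably many families. Since $S$ is very general, generic smoothness
shows that $H^1(T_Y(-\log B))\to H^1(T_S)$ is onto. Therefore
$\chi(T_S)\ge\chi(T_Y(-\log B))$. For each point $z$ blown up by $\pi$, let $m_z\ge1$ be the
multiplicity of the proper transform of $C$. Let $b_z\le2$ be the number of branches at $z$ of
$\Theta$ and of the exceptional curves. Write $B=\widetilde C+B'$. Then
$$
0\le\sum_z2+\sum_{G\subset B}(G^2+1)
=-(K_S+\Theta)\cdot C+B'\cdot\widetilde C-1-\sum_z(2-b_z)(m_z-1).
$$
As $B$ has no cycles, $C$ is unibranch and meets $\Theta$ in at most one point. That point
contributes $1$ to $B'\cdot\widetilde C$. A singular point of multiplicity $m$ outside
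$\Theta$ contributes at most $1-2(m-1)\le1-m$ to the right hand side. This gives the first
inequality, and $\Theta=0$ gives the second.
\end{proof}

In particular, a connected negative semi-definite curve in $\pi(B)$ is either a $(-1)$-curve or a
\emph{fibre}. By a fibre we mean a smooth rational curve of square $0$, or two $(-1)$-curves with
intersection number~$1$.

\section{Polygons}\label{section:polygons}

Fix $g\ge1$ that bounds the number of Puiseux pairs of every branch of every curve $C$ with
$L\cdot C\le2\nu V$. Let $\varphi$ minimize $\sigma$ on $\mathcal F(N,g)$, and suppose that
$\sigma=\sigma(\varphi)\le\nu$. Put $F=F_\sigma$ and $\epsilon=(\nu-\sigma)V\ge0$.
Then $M_\sigma\ge0$ on $\mathcal F(N,g)$, with equality at $\varphi$. We delete repetitions and
valuations that are never active.

Let $B_t=\operatorname{Supp}N_t$. It increases with $t$, and it is the full preimage of its image
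in $S$, since $P_t$ is nef. Its inactive components are orthogonal to $P_t$, and we call them
\emph{null}. They form a negative definite curve, so $B=\bigcup_{t<T}B_t$ has finitely many
components. We choose $Y$ so that $B$ has simple normal crossings and contains all exceptional
curves.

The coefficients of $N_t$ are convex piecewise linear functions of $t$. We ignore their
finitely many break points. Each $v_i$ is active on an interval $(t_i^-,t_i^+)$, and we say that it
is \emph{born} at $t_i^-$ and \emph{dies} at $t_i^+$. A \emph{predecessor} of $v_i$ is a
proportional valuation that is born earlier.

\begin{lemma}\label{lemma:end}
The divisor $K_Y+B$ is not pseudo-effective, $\sigma>0$ and $F(T)\le0$. If $F(T)<0$, then
$P_T=hf$, where $h>0$, and $f$ is the class of a fibre of a ruling of $Y$ such that $B\cdot f=1$.
\end{lemma}

\begin{proof}
Decreasing $T$ does not decrease $M_\sigma$. So $F(t)\le0$ for some $t$ arbitrarily close to $T$,
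and then $(K_Y+B)\cdot P_t\le-\nu P_t^2<0$. Lemma~\ref{lemma:general} gives
$\pi^*K_S\cdot N_t\le0$ for all $t$, so that $M_0>0$ and $\sigma>0$.

Suppose that $F(T)<0$. Then $P_T^2=0$, since otherwise we could increase $T$. Near $T$, the
anticanonical degree of $P_t$ is bounded below by a positive number, uniformly on all models. By the
minimal model program, a nef and big class $Q$ with $K\cdot Q<0$ has degree at most
$3Q^2/(-K\cdot Q)$ on the fibre of a ruling or on the pull-back of a line. By the Hodge index
theorem, for $Q=P_t$ and $t$ close to $T$ this class is a fibre $f$, which depends neither on $t$ nor on the
model. So $P_T\cdot f=0$ and $P_T=hf$. Finally, $(K_Y+B)\cdot f<0<N_T\cdot f$.
\end{proof}

If $F(T)<0$, then the component of $B$ that meets $f$ is active up to time $T$. We call the
corresponding valuation \emph{horizontal}. If $F(T)=0$, no valuation is horizontal.

Fix $v=v_i$ and drop the index. Rescale and shift $t$ so that $v=\ord_E$ and $c_i=0$.
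For $q\in E$ and $t^-<t<t^+$, the \emph{arm} at $q$ is the connected component of $B_t-E$ that
contains $q$, or the empty set. Let $\Omega_t$ be the divisor supported on $B_t$ that has
coefficient $1$ along the active curves and makes $K_Y+\Omega_t$ orthogonal to the null curves.
Let $n_q(t)$ and $d_q(t)$ be the coefficients of $N_t$ and $\Omega_t$ along the curve of the arm
that passes through $q$, or zero if the arm is empty. Thus $\sum d_qq$ is the different on $E$
after the null curves are contracted, and
$$
h(t)=\pi^*L\cdot E-tE^2-\sum_qn_q(t),\qquad
\chi(t):=-(K_Y+\Omega_t)\cdot E=2-\sum_qd_q(t).
$$
We call an arm \emph{open} if $d_q<1$, and \emph{closed} otherwise. We need three facts.

\begin{itemize}
\item[(F1)] An arm is open if and only if it has no active curve and its contraction is purely
log terminal along $E$. Then $d_q=1-\frac1m$ and $n_q'\in\frac1m\mathbb Z$, where $m\ge1$ is the order
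of the cyclic quotient singularity \cite[\S3.3, \S4.1]{Ko}.
\item[(F2)] Choose for each $q$ a time at which its arm is open. Then $E^2+\sum n_q'$ is the
square of the projection $E^*$ of $E$ orthogonal to these arms. Its sign tells whether their union
with $E$ is negative definite, degenerate or indefinite.
\item[(F3)] The number $d_q$ is constant on every interval where $n_q$ is linear. Indeed, if the
coefficient of a curve $G$ is linear there, then $P_t\cdot G$ is concave. So either it is positive
throughout, or it vanishes and the coefficients of the neighbours of $G$ are linear as well.
\end{itemize}

Consider the convex polygon
$$
\Delta_q=\big\{(t,z):t^-\le t\le t^+,\ n_q(t)\le z\le n_q(t)+h(t)\big\}.
$$
We define a signed measure $\m$ on its boundary. It is $(1-d_q)dt$ on the \emph{near side}
$z=n_q$, and $(1-\sum_{q'\ne q}d_{q'})dt$ on the opposite \emph{far side}. On the initial edge
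$t=t^-$ it is $dz$ if $v$ has no predecessor. This edge is then a point, unless $E$ is a curve of $S$
that is not in $B_{t^-}$. If $v$ is horizontal, $\m$ is $dz$ on the segment of the final edge that has
length $-F(T)=h(T)-\epsilon$ and is adjacent to the near side. Elsewhere $\m$ is zero.

We call $q$ \emph{permitted} if the monomial valuations at $q$ close to $v$ have complexity at
most $g$. Every point is permitted if $v$ is monomial on $S$, or if $v=\ord_C$ with $C$ smooth or
$L\cdot C\le2\nu V$. If $v$ is centred at a point $p$ and is not monomial, its \emph{back point}
is the point whose arm contains the first exceptional curve over $p$. The back point is permitted,
and so is every point whose arm contains another $E_j$ lying over $p$.

\begin{proposition}\label{proposition:variation}
Let $u=u_0+u_1t+u_2z$. Suppose that $u_2=0$, or that $u_2>0$ and $q$ is permitted. Then
$$
\int u\,d\m\le2\sigma\int_{\Delta_q}u\,dt\,dz.
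$$
\end{proposition}

\begin{proof}
Let $\eta>0$ be small. Replace $c_i$ by $\eta u_0$, and $v$ by the monomial valuation at $q$ with
weight $1+\eta u_1$ along $E$ and weight $\eta u_2$ along the other branch of $B$ (or along any
transversal germ if there is none). At time $t$ the new condition is the half-plane
$\{(t',z):t'+\eta u\ge t\}$. To first order, its boundary meets the two sides of $\Delta_q$ at the times
$t-\eta u_{\rm near}$ and $t-\eta u_{\rm far}$.

Outside intervals of length $O(\eta)$ around the break points and $T$, the null curves remain null
and no new curve of $S$ appears. So $N_t$ changes in two steps: the coefficient of $E$ becomes
$t-\eta u_{\rm far}$, and the corner at $q$ is cut up to $t-\eta u_{\rm near}$. The two steps change
$(K_Y+D_t)\cdot P_t$ by $-\eta\chi u_{\rm far}$ and $\eta(1-d_q)(u_{\rm far}-u_{\rm near})$.
Hence $F(t)$ changes by
$$
\eta\Big(2\sigma\int u\,dz-(1-d_q)u_{\rm near}-(\chi-1+d_q)u_{\rm far}\Big)+o(\eta).
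$$

On the short intervals the new $P_t$ is close to the old one, and
$(K_Y+D_t)\cdot P_t=(K_Y+B_t)\cdot P_t$. So they contribute $o(\eta)$, except in two places.
The first is the birth of $v$, when $E$ enters $B_t$ with $P_t\cdot E>0$. At time $t^-+\eta\theta$,
the new $h$ equals, up to $o(1)$, the length of the part of the initial edge where $u<\theta$. This
contributes $-\eta\int u\,dz$ over the initial edge.

The second is $T$. If $F(T)=0$, we decrease $T$ by a large multiple of $\eta$, at cost $o(\eta)$.
If $F(T)<0$ and $v$ is not horizontal, we keep $T$, since $P_t\cdot f$ does not change near $T$.
Suppose that $v$ is horizontal. Let $h_\theta$ be the length of the part of the final edge where
$u>\theta$. Sections that vanish along the fibre through $q$ show that the new
$P_{T+\eta\theta}$ is $h'f+o(1)$ with $h'\ge h_\theta$. So the new $F$ is at most
$\epsilon-h_\theta+o(1)$. Stopping just before $h_\theta$ drops to $\epsilon$ gives the term
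$-\eta\int u\,d\m$ of the final edge.

Altogether, $0\le M_\sigma\le\eta(2\sigma\int u-\int u\,d\m)+o(\eta)$.
\end{proof}

\section{Roots}\label{section:roots}

We call $v$ a \emph{root} if it has no predecessor and all its arms are open just after its birth.
We will show that there is at most one root.

Suppose that $v$ has no predecessor, and that no arm contains an active curve just after its birth.
Let $N$ be the part of $N_{t^-}$ supported on $E$ and these arms. Then
$0=P_{t^-}\cdot N=\pi^*L\cdot N-N^2$, so that $N=0$ by the Hodge index theorem. In particular,
\emph{the centre of a root is disjoint from $\pi(B_{t^-})$}. By the next lemma, a root is either
monomial or the valuation of a smooth curve.

\begin{lemma}\label{lemma:arms}
Consider an arm without active curves, whose image in $S$ is a point, a $(-1)$-curve or a fibre.
\begin{enumerate}
\item If $v=\ord_C$, the image is not a fibre. The arm is open if and only if $C$ is smooth there and
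transversal to the image.
\item If $v$ is monomial at $p$, the arm is open if and only if at most one of its curves passes through
$p$, and $v$ is monomial along that curve. Use the exponents $(x,y)$ as coordinates on the polygon,
so that the arm corresponds to the $x$-axis. Then the edge of an open arm carries the lattice measure.
Its direction is $(1,0)$, $(1,1)$ or $(0,1)$ in the three cases.
\item If $v$ is centred at a point and is not monomial, the back arm has $d_q>1$, unless its image is
a fibre. Any other such arm is open and is contracted by $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the arm is a negative definite full preimage, so it contracts to a smooth point.
In general, an arm is open exactly when its minimal resolution is a chain that $E$ meets transversally at an
end. All curves of the image are smooth. In (2), such a curve through $p$ meets the end of the
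exceptional chain if $v$ is monomial along it, and creates a fork otherwise. Two such curves also
create a fork. The directions are obtained by solving $P_t\cdot G=0$ for the curves $G$ of the arm.
In (3), every smooth curve through the centre meets the back arm. This arm has a fork with two branches
of coprime determinants greater than $1$, so it is not log canonical. Adding a $(-1)$-curve of $S$, which has
square at most $-2$ on the minimal resolution, does not decrease $d_q$.
\end{proof}

Let $\Gamma(v)$ be the union of $E$ and of all open arms of $v$ at all times. We call $v$
\emph{wide} if it is horizontal or $\Gamma(v)$ supports a divisor of positive square.

\begin{lemma}\label{lemma:narrow}
Suppose that $v$ has no predecessor and is not horizontal, and that a closed arm of $v$ never becomes open.
If $v$ has a back point, suppose also that its back arm is closed. Then $\pi(\Gamma(v))$ is not a
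point, a $(-1)$-curve or a fibre.
\end{lemma}

\begin{proof}
Suppose that it is. If $\chi\le0$ at all times, then $u=t^--t$ contradicts
Proposition~\ref{proposition:variation}. So we exclude this case.

Call an arm essential if $d_q>0$ or it contains a curve of $S$. By Lemma~\ref{lemma:arms}, at most two
essential arms are open, and an open essential arm with $d_q<\frac12$ is the only one. Let $q_0$ and $q_1$
be the first two points to become essential, completed by general points if necessary. Let $t_*$ be
the time when a third appears, or $t^+$ if none does. After $t_*$ we have $\chi\le0$, and the far sides of
$\Delta_{q_0}$ and $\Delta_{q_1}$ have non-positive density. Before $t_*$ the two polygons coincide.

On each side, the density is therefore positive on an initial arc and non-positive afterwards. For times
$s_0$ and $s_1$, cut these two arcs at $s_0$ on the side of $q_0$ and at $s_1$ on the side of $q_1$.
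Let $(s_0,s_1)$ move from $(t^+,t_*)$ to $(t_*,t_*)$ in $\Delta_{q_0}$, and then to $(t_*,t^+)$ in
$\Delta_{q_1}$.

We apply Lemma~\ref{lemma:arcs} to the cut arcs. They do not converge, by (F2). If no arm has an edge of the
third kind in Lemma~\ref{lemma:arms}(2), their densities are non-increasing with respect to $s=t$.
Otherwise one arc has the directions $(1,0),(0,1)$ or $(1,0),(1,1),(0,1)$, or a part of this list, and
the other is vertical. Write $t=ax+by$, and take $s=\theta x+by$ with $\theta=\min(a,b)$.
In the second case, let $\theta$ decrease to $0$ as the end of the cut arc runs along the edge $(1,1)$.
The densities are again non-increasing.

We obtain a continuous family of affine functions $u$ with $\int_\Delta u\le0$. If equality holds, the face
where $s$ is minimal is an edge of positive mass on which $u>0$. At both ends of the family, all the positive
mass lies on the arcs and on this face, so that $\int u\,d\m>2\sigma\int_\Delta u$. By
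Proposition~\ref{proposition:variation}, for fixed $t$ the first $u$ is larger on the side of $q_0$, and the last
$u$ is larger on the side of $q_1$. If $v$ has a back point, take it as $q_0$. Its arc is then a point, and the first
statement already contradicts Lemma~\ref{lemma:arcs}. Otherwise both points are permitted, and some $u$ in the family
depends only on $t$. For $t>\max(s_0,s_1)$ we have $u\le0$ and $\chi\le0$. So
$\int u\,d\m>2\sigma\int_\Delta u$ for this $u$ as well, which is impossible.
\end{proof}

\begin{lemma}\label{lemma:reopen}
Suppose that an arm of $v$ is closed at some time and open at a later time $t$. Let $\Gamma\subset B$ be a connected
full preimage that contains the arm at time $t$, and contains every component of $B_{t^-}$ that it meets.
Then $\Gamma$ is not negative definite. If $v$ is a root and $E\subset\Gamma$, then $\Gamma$ is not negative
semi-definite.
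\end{lemma}

\begin{proof}
Suppose the contrary. By Lemma~\ref{lemma:arms}, the arm contained an active curve at some time before $t$.
Consider the valuations that died before $t$ and whose curves lie in the arm, together with those that died by the time $t^-$
and whose curves lie in $\Gamma$. Let $w$ be the first of them to die. It has no predecessor and is not horizontal.
Its open arms lie in $\Gamma$, because after $t^-$ they cannot contain $E$.

No open arm of $w$ contains a fibre. In the first case $\Gamma$ contains none. In the second case, such an arm
would either contain the active curve $E$, or pass over the centre of $v$ before its birth.
By Lemma~\ref{lemma:arms}, an arm of $w$ can therefore become open only after a valuation in it dies, which
the choice of $w$ excludes. This contradicts Lemma~\ref{lemma:narrow}.
\end{proof}

\begin{proposition}\label{proposition:root}
Every root is wide, and there is at most one root.
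\end{proposition}

\begin{proof}
If $v$ is a root, then $\Gamma(v)$ is a full preimage. So the first assertion follows from
Lemmas~\ref{lemma:reopen} and~\ref{lemma:narrow}.

Let $v_1$ and $v_2$ be roots. Suppose that an open arm of $v_1$ contains $E_2$. Then $v_2$ has already died, so it is not
horizontal. Moreover, $\Gamma(v_2)$ lies in this arm, which is negative definite. This is impossible, and the same holds with
$v_1$ and $v_2$ interchanged. Since the centre of a root avoids $\pi(B_t)$ until its birth, it follows that $\Gamma(v_1)$
and $\Gamma(v_2)$ are disjoint. By the Hodge index theorem, one of the roots is horizontal. Then the curve $\Gamma$ of the other
lies in a fibre of the ruling, so the other root is not wide.
\end{proof}

\section{Proof of the main result}\label{section:proof}

Let $K_Y+\Theta_Y$ be the pull-back of one of the divisors
\begin{equation}\label{equation:list}
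K_S,\qquad K_{\operatorname{Bl}_pS},\qquad K_S+C_1,\qquad K_S+C_1+C_2.
\end{equation}
Here $p$ is a point blown up by $\pi$, and $C_1,C_2\subset\pi(B)$ are $(-1)$-curves with $C_1\cdot C_2=1$.
Let $r$ denote the corresponding log discrepancy. By Lemma~\ref{lemma:general}, the divisor $K_Y+\Theta_Y$ is non-positive
on every component of $B$.

Suppose that $v=\ord_E$ maximizes $r$ among the $v_i$. Put $r=r(v)$ and
$$
\Xi=rN_t'+\Theta_Y-\Omega_t.
$$
The coefficient of $\Xi$ is zero along $E$, and is $(r-r(v_j))/\lambda_j\ge0$ along any other active curve $E_j$.
It is non-negative along the curves that meet $B_t$ without lying in it. For a null curve $G$ we have
$\Xi\cdot G=(K_Y+\Theta_Y)\cdot G\le0$. By the negativity lemma, $\Xi$ is effective near $B_t$. Write
$\Xi|_E=\sum\gamma_qq$. Then
\begin{equation}\label{equation:gamma}
\gamma_q=rn_q'+\theta_q-d_q\ge0,\qquad \chi-rh'=\gamma_\infty+\sum_q\gamma_q,
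\end{equation}
where the $\theta_q$ and $\gamma_\infty=-(K_Y+\Theta_Y)\cdot E\ge0$ are integers independent of $t$.
If $\gamma_q=0$, then the active valuations nearest to $E$ in the arm at $q$ also maximize $r$.

\begin{lemma}\label{lemma:columns}
Suppose that $r>0$. Let $0\le j\le\gamma_\infty$ be an integer, and put $x=rz+(\theta_q-1+j)t$ on $\Delta_q$.
Draw the lines $x=\mathrm{const}$ vertically, with $t$ increasing upwards. Then $\m=dx$ on the lower boundary,
and $\m=\rho\,dx$ with $|\rho|\le1$ on the upper boundary. On a vertical edge, $\m$ is non-negative and uniform.
\end{lemma}

\begin{proof}
Let $\xi=dx/dt$ on the near side and $\xi=-dx/dt$ on the far side, and let $\mu=d\m/dt$.
By \eqref{equation:gamma}, we have $\xi+\mu\ge0$ on both sides. If $\mu>0$, then all the arms that make up the side
are open, and at most one of them has $d_q>0$. So $\xi\in\mu\mathbb Z$ by (F1). Hence $\mu=-\xi$ if $\xi<0$,
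and $|\mu|\le\xi$ if $\xi>0$. For $\xi=0$ use (F3). On the final edge $dz\le dx$.
If the initial edge has positive mass, then $E$ is a curve of $S$, so that $r=1$.
\end{proof}

\begin{proposition}\label{proposition:maximum}
If $r(v_i)>0$ for some $i$, then the maximum of $r$ is attained by a root.
\end{proposition}

\begin{proof}
Among the valuations that maximize $r$, let $v$ be the first to die. In case of a tie, choose it non-horizontal.
It has no predecessor, since a predecessor would have larger $r$. Suppose that $v$ is not a root.

We claim that, just after the birth of $v$, there is a permitted point $q$ whose arm contains an active curve or has
$d_q>1$. This is clear if $v$ is monomial. If $v=\ord_C$, then $\chi\ge h'$ by \eqref{equation:gamma}.
So Proposition~\ref{proposition:variation} with $u=t^+-t$ gives $1\le2\sigma(t^+-t^-)\le2\nu V/(L\cdot C)$, and
all points are permitted. If no arm contains an active curve, then $C$ is singular, and a singular point has $d_q\ge2$.
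Finally, let $v$ be centred at $p$ and not monomial. If another active curve lies over $p$, take its arm. Otherwise
all the curves over $p$ are orthogonal to $P_{t^-}$, and we take the back arm. If it has no active curve, its image is negative
definite, and Lemma~\ref{lemma:arms}(3) applies.

Apply Lemma~\ref{lemma:columns} with $j=0$. The near side starts with $\mu\le0$, so $\xi\ge0$ along all of it. Let
$y=t-\alpha x-\mathrm{const}$ vanish on the first lower edge. Then $\alpha\ge0$, and an upper edge of positive slope must belong
to the near side. Such an edge has $\rho\le0$. Indeed, otherwise the arm at $q$ has become open, and we contradict
Lemma~\ref{lemma:reopen} as follows. If the initial edge is not a point, take this arm for $\Gamma$. If it is a point, take the union of this
arm with $E$ and the other arms at birth, which is negative definite by (F2).

Lemma~\ref{lemma:falling} now gives a line $y=l(x)$ of non-negative slope through the centroid. For fixed $t$, the function
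$u=l(x)-y$ is non-decreasing in $z$. By Proposition~\ref{proposition:variation}, we are in the exceptional case of that lemma:
the polygon is a rectangle with $\rho=1$. On its left edge $\gamma_q=0$ and $d_q=1$. So the arm contains an active valuation
that maximizes $r$. The upper edge has positive mass, so either this valuation dies before $v$, or $v$ is horizontal.
Both contradict the choice of $v$.
\end{proof}

Taking $K_S$ in \eqref{equation:list}, we see that a root exists. It is unique by Proposition~\ref{proposition:root}, so
\emph{it maximizes $r$ for every divisor in \eqref{equation:list}}. From now on $v$ is the root. It is born at $t=0$.
We say that one of its arms \emph{starts} when it first contains an active curve or a curve of $S$.

For small $t$ the polygon has lattice coordinates $(x,y)$ with $t=ax+by$, and it has edges along both axes.
Let $q_0$ and $q_1$ be the points that correspond to the side along the $y$-axis and to the other side. We consider three situations.
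\begin{itemize}
\item[(I)] $v=\ord_C$ with $C^2\ge0$, and $(a,b)=(0,1)$. We use $K_S$. The arm $q_0$ is the first to start,
and $q_1$ is general.
\item[(II)] $v$ is monomial at $p$ with weights $a\le b$. We use $K_{\operatorname{Bl}_pS}$. If $a=1$, we choose $q_1$ as the
first available arm to start. If also $b=1$, we choose $q_0$ as the second.
\item[(III)] $v$ is monomial along a $(-1)$-curve $C_1\subset\pi(B)$ with $v(C_1)=a\ge b>0$, and no arm starts before the arm $q_0$ of $C_1$.
We use $K_S+C_1$. If $a=1$, we choose $q_1$ as the next arm to start.
\end{itemize}
In each case $r=b$, and $x$ is one of the functions in Lemma~\ref{lemma:columns} for $\Delta_{q_0}$.
Likewise, $-x$ is one of them for $\Delta_{q_1}$.

\begin{lemma}\label{lemma:overhang}
In each of these situations, the lower boundary of $\Delta_{q_0}$ is not contained in the $x$-axis.
\end{lemma}

\begin{proof}
Suppose that it is. Let $t_0$ be the time when the arm $q_0$ starts, and let $t_*$ be the first time when an arm other than $q_0$ and $q_1$ starts.
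If this never happens, we take $t^+$. Then $t_*\ge t_0$, except possibly in (II) with $a<b$. Let $\bar t$ be the value of $t$ at the centroid.
For a line $y=l(x)$ through the centroid, put $I(l)=\int(l-y)\,d\m$. By Proposition~\ref{proposition:variation}, we have $I(l)\le0$ in
$\Delta_{q_0}$ if $l'\ge-a/b$, and in $\Delta_{q_1}$ if $l'\le-a/b$.

Suppose first that $t_*<2\bar t\le t_0$, so that $a<b$. We claim that $\xi-\mu\ge1/b$ on the far side of $\Delta_{q_0}$ after $t_*$.
Consider an arm that has started at a smooth point of the weighted blow-up, and let $\kappa>0$ be the increase of $n_q'$.
Then $b\kappa\ge d_q$ by \eqref{equation:gamma}, and $\kappa+d_q\ge1$ by (F1). So this arm adds $b\kappa+d_q\ge\frac{2b}{b+1}$ to $\xi-\mu$.
If $a=1$, there are two such arms, and $\xi-\mu\ge\frac{4b}{b+1}-2\ge\frac1b$. If $a\ge2$, then $b\ge3$, and the arm $q_1$ alone gives
$\xi-\mu\ge-1$ by Lemma~\ref{lemma:columns}. So $\xi-\mu\ge\frac{2b}{b+1}-1\ge\frac1b$. Now apply Lemma~\ref{lemma:flat}(2) to the line
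$t=\bar t$. Since $\psi^2/4l\ge\psi-l=(t-\bar t)/b$, we obtain the contradiction
$$
I(l)>\int_{2\bar t}^{t_0}\frac{t-\bar t}{b^2}\,dt-\int_0^{t_0}\frac{t-\bar t}{b^2}\,dt=0.
$$

If $t_0<2\bar t$, then Lemma~\ref{lemma:flat}(1) gives a line in $\Delta_{q_0}$ with $l'\ge-a/b$ and $I(l)\ge0$.

If $\min(t_0,t_*)\ge2\bar t$, then the lower boundary of $\Delta_{q_1}$ also lies in the $x$-axis. This is clear in (I). In the other cases $h(0)=0$, so $h$
cannot be linear on $[0,2\bar t]$, and the arm $q_1$ starts before $t_*$. The line through the midpoint of the left edge has
$l'\le-a/b$, and $I(l)\ge0$ by Lemma~\ref{lemma:flat}(2).

In the last two cases we get $I(l)=0$. So the polygon is a trapezoid with midline $l$. Its upper edge has $\rho=1$, and hence has integer slope.
If the midline is $t=\bar t$, the two polygons coincide. It follows in all cases that the barycentre of $\m$ is the centroid. Let $X$ be the width,
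let $\psi_0>0$ and $\psi_1$ be the lengths of the vertical edges, and let $\varepsilon\in\{0,1\}$ be the density on the right one. Comparing
$x$-coordinates, we get
$$
\frac{\varepsilon\psi_1-\psi_0}{2X+\psi_0+\varepsilon\psi_1}=\frac{\psi_1-\psi_0}{3(\psi_0+\psi_1)}.
$$
As $X$ divides $\psi_1-\psi_0$, the polygon is either a rectangle with $\varepsilon=1$, or the triangle with $\psi_0=X$ and $\psi_1=0$.
Then $P_T=0$ or $v$ is horizontal, and $\epsilon=0$. By the Hodge index theorem, $N_T$ is supported on $E$ and its arms.

For the rectangle, $L=\pi_*(P_T+N_T)$ is a combination of two fibre classes with intersection number $1$. So $S=\PP^1\times\PP^1$.
For the triangle, $u=\pm1$ gives $\nu=3/X$. Moreover, $Q=L/X$ is integral: it is $\pi_*f$ if $v$ is horizontal, and otherwise it is $m\pi_*E^*$,
where $1/m$ is the density of the hypotenuse. Since $K_S\cdot Q=-3Q^2$, adjunction gives $S=\PP^2$. Both contradict $n\ge2$.
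\end{proof}

\begin{theorem}\label{theorem:minimizer}
Either all the $v_i$ are multiples of $\ord_C$ for a $(-1)$-curve $C$, or there is only one $v_i$, and it is monomial along
$(-1)$-curves $C_1$ and $C_2$ with $C_1\cdot C_2=1$. These curves have $L$-degree at most $-K_S\cdot L$.
\end{theorem}

\begin{proof}
Suppose that the root is $\ord_C$. In situation (I), the far side has $\xi\ge C^2\ge0$, which contradicts Lemma~\ref{lemma:overhang}.
So $C$ is a $(-1)$-curve. For $K_S+C$ the root has $r=0$. Hence so do all the $v_i$, which are therefore multiples of $\ord_C$.

Suppose that the root is centred at a point $p$. By Lemma~\ref{lemma:overhang} in situation (II), the edge that follows the $x$-axis is a lower edge.
So the arms on the far side are open along it, and by (F2) their image in $S$ is negative definite. This image is then a $(-1)$-curve $C_1$,
along which $v$ is monomial with the larger weight. Thus $C_1$ becomes null before any of these arms is closed. If $a<b$, the
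remaining arm may start earlier. This does not affect the proof of Lemma~\ref{lemma:overhang} in situation (III), where that arm is $q_1$ and only
$t_*\ge t_0$ is used. In the same way we get a second $(-1)$-curve $C_2$ through $p$, which becomes null before its arm is closed.
By Lemma~\ref{lemma:general}, we have $C_1\cdot C_2=1$.

For $K_S+C_1+C_2$ the root has $r=0$. So all the $v_i$ are monomial along $C_1$ and $C_2$, and \eqref{equation:gamma} applies to each of them with $r=0$.
It gives $d_q\le1$ for the arms that lead to $C_1$ and $C_2$, and $d_q=0$ for all other arms.

Suppose that there are several valuations. Let $w$ be the last to be born. It is not the root. Consider its arms towards $C_1$ and $C_2$. If $w$ is a multiple of
$\ord_{C_j}$, use a general point for the arm towards $C_j$. Once one of these arms is open, it stays open, and its null curves accumulate. So the divisor
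$\Xi$ increases on it by the negativity lemma, and the density $1-d_q$ is non-decreasing. Moreover, an open arm towards $C_j$ contains $C_j$.
Indeed, either the root is already dead, or $w$ lies in the arm of the root towards $C_j$. By (F2), two open edges on opposite sides therefore do not
diverge as $t$ increases.

If neither arm ever opens, then $u=t-t^+$ contradicts Proposition~\ref{proposition:variation}. Otherwise, let $q$ be the arm that opens later or never.
Apply Lemma~\ref{lemma:arcs} to $\Delta_q$ with $s=t^+-t$. By Proposition~\ref{proposition:variation}, we are in its equality case, and the final edge has no mass.
This edge is not a point, so $t^+=T$. If the arm $q$ never opens, all the mass lies on one straight edge of the far side. Then minus the distance to that edge
violates Proposition~\ref{proposition:variation}. If it opens, the last edges of the two sides are parallel. By (F2), the curve $B$ is then negative semi-definite.
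Since the root has died before $T$, it is not wide, contrary to Proposition~\ref{proposition:root}.

Finally, $\m\ge0$ for the root in both cases. The degree of each curve in the statement is the mass of an edge along an axis. The total mass is
$2\sigma\int h\le\nu V=-K_S\cdot L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Suppose that a non-trivial test configuration has non-positive Mabuchi functional. Choose $N$ and $g$ so that $\mathcal F(N,g)$ contains its filtration, and
let $\varphi$ be a minimizer. If $\sigma(\varphi)=\nu$, we take for $\varphi$ the filtration of the test configuration, so that its valuations are divisorial.
In the first case of Theorem~\ref{theorem:minimizer}, the coefficient of $C$ in $N_t$ is convex in $t$. Taking it as the variable of integration, we see that
$M_\nu(\varphi)$ is a positive combination of numbers $\Phi(\ord_C,c)$. In the second case $M_\nu(\varphi)=\Phi(v,c)$. If $\sigma(\varphi)<\nu$, we can
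make the weights rational, keeping $\Phi(v,c)<0$. So $\Phi(v,c)\le0$ for some $v\in\mathcal V$, and the inequality is strict if $(S,L)$ is not $K$-semistable.

Conversely, suppose that $\Phi(v,c)<0$ for some $v\in\mathcal V$. We may assume that $c$ is rational and $c<\tau(v)$. Let $0=t_0<\dots<t_l=c$ be the break points of
$N_t$, and let $\varpi$ be the coordinate on $\mathbb A^1$. For a sufficiently divisible $k$, blow up the ideal
$\sum_j\pi_*\mathcal O_Y(-kN_{t_j})\varpi^{k(c-t_j)}$ on $S\times\mathbb A^1$. Since the $P_{t_j}$ are nef, we obtain a relatively nef test configuration.
The proof of Lemma~\ref{lemma:Mabuchi} shows that its Mabuchi functional is $2\Phi(v,c)/V$. A small ample perturbation destabilizes $(S,L)$.

Finally, suppose that $(S,L)$ is $K$-semistable and $\Phi(v,c)=0$ for some $v\in\mathcal V$. By the above, this filtration is a minimizer. The function $\Phi(v,\cdot)$
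is piecewise cubic with rational coefficients. Either $c$ is a double root, or it is determined by $P_c\cdot f=0$ as in Lemma~\ref{lemma:end}.
So we may assume that $c$ is rational. By Lemmas~\ref{lemma:general} and~\ref{lemma:end}, the number $\pi^*K_S\cdot P_t$ is non-decreasing, and it is negative unless
$P_t=0$. In both cases of Theorem~\ref{theorem:minimizer} we have $\chi\ge0$, so $(K_Y+E)\cdot P_t$ is non-decreasing too. Hence $K_Y\cdot P_t<0$ unless $P_t=0$.
A nef $\mathbb Q$-divisor of negative canonical degree on a rational surface is semiample: it is a multiple of a fibre, or its null locus contracts to rational
singularities. Thus all the $P_{t_j}$ are semiample, and the filtration is finitely generated. It defines a non-trivial test configuration with vanishing Mabuchi functional,
so $(S,L)$ is not $K$-stable.
\end{proof}

\appendix
\section{Inequalities}\label{section:inequalities}

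We use Favard's inequality: a non-negative concave function on $[0,1]$ satisfies $\int f^2\le\frac43(\int f)^2$. Equality holds only if the region under its graph is a triangle.

\begin{lemma}\label{lemma:arcs}
Let $\Delta=\{z_1(s)\le z\le z_2(s)\}$ be a convex polygon on which $\min s=0$. Let $\alpha_i$ be the graph of $z_i$ over $[0,c_i]$, where $c_1\ge c_2\ge0$ and $c_1>0$.
If $c_2>0$, suppose that the last slope of $\alpha_1$ does not exceed that of $\alpha_2$. Let $\m$ be a measure on $\partial\Delta$ that is non-negative on the face $s=0$,
has non-negative non-increasing density with respect to $ds$ on each arc, and is non-positive elsewhere. Then a non-zero affine function $u$ that vanishes at the
$ds$-barycentres of both arcs can be chosen so that it is non-increasing in $z$, non-positive on the rest of the boundary, and
$$
\int u\,d\m\ge0\ge\int_\Delta u.
$$
If $\int_\Delta u=0$, then the face $s=0$ is an edge with $u>0$ in its interior, $\alpha_1$ is a segment, and $\alpha_2$ is a point or a parallel segment.
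\end{lemma}

\begin{proof}
We may assume that $c_1=1$ and that the last slope of $\alpha_1$ is zero. Put $c=c_2$. Let $\bar z_i$ be the mean of $z_i$ on $\alpha_i$, so that
$\theta=\bar z_2-\bar z_1\ge0$. Take
$$
u=\theta\Big(\frac12-s\Big)-\frac{1-c}2(z-\bar z_1).
$$
If $\theta=0$, then $c=0$, the function $u$ vanishes on $\alpha_1$, and $u\le0$ on $\Delta$. If $c=1$, the lemma holds because $z_2-z_1$ is non-decreasing on $[0,1]$.
So assume that $\theta=1$ and $c<1$.

Put $p=u(s,z_1)$ and $q=u(s,z_2)\le p$. On $[0,1]$, the function $p$ is concave with mean zero and $p'\ge-1$. The function $q$ is convex, and on $[0,c]$ it has mean zero and
$q'\le-1$. Hence $p(0)\ge q(0)\ge0$ and $q(c)\le-\frac c2$, while $p(1)=-e$ with $0<e\le\frac12$. So $u\ge0$ on the face $s=0$, it changes sign once along each arc, and
$u\le0$ on the rest of the boundary. This gives $\int u\,d\m\ge0$.

Favard's inequality for $p+e$ gives $\int_0^1p^2\le e^2/3$. On the other hand,
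$$
\int_0^1q^2\ge\frac{c^3}{12}+\frac{1-c}3\Big(e^2+\frac{ec}2+\frac{c^2}4\Big)=\frac{e^2}3+\frac{c(1-2e)(2e+c)}{12}\ge\frac{e^2}3.
$$
Since $u\le0$ for $s\ge1$, we get $(1-c)\int_\Delta u\le\int_0^1(p^2-q^2)\le0$. In the case of equality, $p$ is affine, and $q'=-1$ on $[0,c]$.
\end{proof}

In the next two lemmas, $\Delta=\{0\le x\le X,\ \lambda(x)\le y\le\psi(x)\}$ is a convex polygon. The measure $\m$ is $dx$ on the lower boundary, $\rho\,dx$ with $|\rho|\le1$ on the upper
boundary, and $\varepsilon_0dy$ and $\varepsilon_1dy$ on the left and right edges, where $\varepsilon_i\ge0$ are constants. All lines $y=l(x)$ pass through the centroid of $\Delta$, and
$I(l)=\int(l-y)\,d\m$. The first lemma is a numerical counterpart of Matsushima's obstruction.

\begin{lemma}\label{lemma:flat}
Suppose that $\lambda=0$.
\begin{enumerate}
\item There is a line with $I(l)\ge0$ that has non-negative slope or passes through the midpoint of the left edge.
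\item If $l'\le0$ and $2l(0)\le\psi(0)$, then
$$
I(l)\ge\int_0^X(1-\rho)\frac{\psi^2}{4l}\,dx+\varepsilon_0\psi(0)\Big(l(0)-\frac{\psi(0)}2\Big).
$$
\end{enumerate}
If $I(l)=0$ in \textup{(1)}, or in \textup{(2)} with $2l(0)=\psi(0)$, then $\psi=2l$ and $\rho=1$.
\end{lemma}

\begin{proof}
The function $w=2l-\psi$ is convex, and $\int\psi w=0$. Each vertical edge contributes $\frac12\varepsilon_i\psi w$ to $I(l)$. The rest of $I(l)$ is the integral of
$$
(1+\rho)l-\rho\psi=\frac{\psi w}{2l}+\frac{(1+\rho)w^2+(1-\rho)\psi^2}{4l}.
$$
In (2) we have $w(0)\le0$. So $w$ changes sign at most once, from negative to positive, and $l>0$ on $[0,X)$. Since $1/l$ is non-decreasing, $\int\psi w/l\ge0$.
This proves (2).

For (1), start with the horizontal line. If $w\ge0$ at both ends, we are done. Otherwise $w<0$ at exactly one end, and we rotate the line until $w$ vanishes there.
Then $w\ge0$ at the other end, and the same argument gives $\int\psi w/l\ge0$. The equality case is read off from the displayed formula.
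\end{proof}

\begin{lemma}\label{lemma:falling}
Suppose that $\lambda$ is non-decreasing, $\varepsilon_0=0$, and $\rho\le0$ wherever $\psi'>0$. Then $I(l)>0$ for some line of non-negative slope, unless $\Delta$ is a rectangle and $\rho=1$.
\end{lemma}

\begin{proof}
We may assume that $X=1$. The functions $p=l-\lambda$ and $q=\psi-l$ are concave, $p+q\ge0$ and $\int p^2=\int q^2$. Take the line of least slope $\alpha$ such that
$p(1)\ge p(0)$ and $p(1)\ge q(1)$. Then $\alpha\ge0$, and one of these two inequalities is an equality. Put $k=\int p$ and $R=2(k-p(0))$, so that $0\le R\le\alpha$.
Favard's inequality gives
\begin{equation}\label{equation:Favard}
\int q^2\le k^2+\frac{R^2}{12}.
\end{equation}
Let $[1-\delta,1]$ be the interval where $\psi'\le0$. On it we have $q'\le-R$. The right edge contributes non-negatively to $I(l)$. So if $I(l)\le0$, then $\int\rho q\ge k$.
Assume this. Note that we cannot have $R>0$, $\delta=1$ and $q'=-R$ everywhere. Indeed, then $\alpha=R$, so $\lambda$ and $\psi$ are constant, which gives $\alpha=0$.

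Suppose that $p(0)\ge0$. Then $k>0$ and $q\ge-p(0)$. By \eqref{equation:Favard},
$$
\int(q^2-2k\rho q+k^2)\le\frac{R^2}{12}.
$$
The integrand is at least $(q-k)^2$ on the interval where $q\ge0$ and $\psi'\le0$, and at least $R^2/4$ elsewhere. If this interval has length $\ell$, the integral is at least
$R^2(\frac{\ell^3}{12}+\frac{1-\ell}4)$. By the remark above, $R=0$. Then $q=k$ and $\rho=1$, so $\Delta$ is a rectangle.

Suppose that $p(0)=-e<0$. Then $q(1)=p(1)\ge0$, so that $q\ge e(1-x)$ and $k\ge-\frac e2$. Now \eqref{equation:Favard} gives $\frac{e^2}3\le k^2+\frac{(k+e)^2}3$.
If $k\le0$, this is an equality, which forces $q=e(1-x)=-p$. This is absurd, so $k>0$ and $\delta>0$. Put $b=q(1-\delta)$. Then $b\ge R\delta$. Since
$\int_{1-\delta}^1q\ge k$, we also have $b\ge\frac k\delta+\frac{R\delta}2\ge\sqrt{2kR}$ and
$$
\int q^2\ge\frac{k^2}\delta+\frac{R^2\delta^3}{12}+(1-\delta)\frac{e^2+eb+b^2}3.
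$$
By \eqref{equation:Favard} and the remark above, $\delta<1$. Normalize $R=1$, so that $k+e=\frac12$. Using $\frac1\delta\ge2-\delta$ and
$\frac{b^2}3\ge\frac k2+\frac{\delta^2}{12}$, we deduce from \eqref{equation:Favard} that
$$
k^2+\frac k2+\frac{e^2}3+\frac{e\delta}3\le\frac{1+\delta}{12}.
$$
If $k\ge\frac14$, then $k^2+\frac k2>\frac16$. If $k<\frac14$, then $\frac{e\delta}3>\frac\delta{12}$ and $\frac k2+\frac{e^2}3\ge\frac1{12}$.
In both cases we get a contradiction.
\end{proof}

\end{document}
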